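\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\allowdisplaybreaks

\begin{document}

\title[Transport noise and blow-up for reaction networks]{Transport noise and blow-up for reaction--diffusion systems with entropy dissipation}
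\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Regularization by noise, finite-time blow-up, mass-action kinetics, detailed balance, transport noise, enhanced dissipation.}
\subjclass[2020]{Primary: 60H50, 35K57, Secondary: 60H15, 35B44}

\begin{abstract}
Agresti, Kniely and Tang showed that transport noise yields global classical solutions, with probability close to one, for complex balanced reaction--diffusion systems without boundary equilibria. We prove this for all complex balanced networks, for all mass dissipating networks, and for every network whose kinetic ODE is locally uniformly bounded. A single event serves for all data in a bounded subset of $L^q$, where $q>d(h-1)/2$ and $h$ is the order of the network. We then show that the probability cannot be raised to one and that the range of $q$ is optimal for all large $h$. To this end, we construct a mass conserving, detailed balanced network without boundary equilibria for which an open set of smooth positive data blows up in finite time. The blow-up occurs without noise in every dimension, and with positive probability for every noise of the class considered. In particular, mass-action systems with entropy dissipation need not have global classical solutions.
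\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the lifetime $\tau$ of classical solutions to the stochastic reaction--diffusion equations (RDEs)
\begin{equation}\label{eq:RDE}
\left\{
\begin{aligned}
\dd v_i-\nu_i\Delta v_i\,\dd t&=f_i(v)\,\dd t+\sqrt{c_d\nu}\sum_{k\in\Z^d_0}\sum_{\alpha=1}^{d-1}\theta_k(\sigma_{k,\alpha}\cdot\nabla)v_i\circ\dd W^{k,\alpha}_t,\\
v_i(0)&=v_{0,i},
\end{aligned}\right.
\end{equation}
on the torus $\T^d=\R^d/\Z^d$. The unknowns $v_1,\dots,v_\ell\geq0$ are concentrations with diffusivities $\nu_i>0$, and $f$ is the mass-action nonlinearity of a reaction network of order $h$. The last term models stirring by an incompressible random velocity with intensity $\nu\geq0$ and finitely many Fourier modes $\theta=(\theta_k)_k$. Precise definitions are in Section \ref{s:prelim}.

For $\nu=0$, it is a long-standing question whether conservation of mass and dissipation of entropy prevent blow-up in mass-action systems; see \cite[Section 7]{P10} and the introductions of \cite{A24,AKT}. Agresti, Kniely and Tang \cite{AKT} recently obtained a positive result for $\nu>0$. They consider complex balanced networks without boundary equilibria. Given $\varepsilon>0$ and a bound on the data in $L^q$ with $q>\frac{d(h-1)}{2}\vee2$, they find a noise for which $\P(\tau=\infty)>1-\varepsilon$, provided the conserved quantities lie in a fixed compact set of positive classes.

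Our first result removes the structural restrictions in that theorem.

\begin{theorem}[Global classical solutions -- Informal version of Theorem \ref{t:global}]\label{t:global_intro}
Fix $\varepsilon,\chi>0$ and a bounded set of non-negative data in $L^q$, where $q>\frac{d(h-1)}{2}$. Suppose that the network is complex balanced, or dissipates mass, or that the solutions of $\dot c=f(c)$ starting near the averages of the data are uniformly bounded. Then, for every sufficiently strong noise with sufficiently small $\|\theta\|_{\ell^\infty}$, there is an event of probability larger than $1-\varepsilon$ on which all these data give global classical solutions. Each of them approaches a solution of $\dot c=f(c)$ in $L^\infty$ at the rate $e^{-\chi t}$.
\end{theorem}

The statement one would like best is stronger: one noise, all data, and probability one. Our second result shows that it is false, already under the hypotheses of \cite{AKT}.

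\begin{theorem}[Blow-up -- Informal version of Theorem \ref{t:blowup}]\label{t:blowup_intro}
For every $d\geq1$ and every sufficiently large $h$, there are a mass conserving, detailed balanced network of order $h$ without boundary equilibria and positive diffusivities with the following properties.
\begin{enumerate}[{\rm(1)}]
\item For $\nu=0$, an open set of smooth positive data leads to blow-up in finite time.
\item If $d\geq2$, the same data lead to blow-up with positive probability for every noise.
\item If $d\geq2$, there is a bounded sequence of smooth positive data in $L^{d(h-1)/2}$ along which, for every noise, the probability of blow-up tends to one.
\end{enumerate}
\end{theorem}

Part (1) answers the deterministic question in the negative. By (2), one cannot take $\varepsilon=0$ in Theorem \ref{t:global_intro}. By (3), the noise has to depend on the size of the data, and the critical exponent $q=\frac{d(h-1)}2$ cannot be included.

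\subsection{Previous works}
For $\nu=0$, quadratic systems have global classical solutions \cite{CGV19,FMT20,S18}; see also \cite{BDD26}. Entropy dissipating systems of any order have global renormalized solutions \cite{F15}. The results closest to Theorem \ref{t:blowup_intro}(1) are those of Pierre and Schmitt \cite{PS97,PS23}, who showed that unequal diffusivities can cause blow-up in spite of mass control. Their nonlinearities are fitted to explicit singular solutions and do not come from a balanced reaction network. We exploit the same basic effect, the concentration of mass that is exchanged between species of different mobility.

The effective diffusion created by high-frequency transport noise was identified by Galeati \cite{G20} and used against blow-up in \cite{FGL21,FL21}. Quantitative estimates and enhanced dissipation are due to \cite{FGL24,L21}. For RDEs with mass control, Agresti \cite{A24} proved that blow-up can be delayed beyond any given time, and prevented if the mass decays exponentially. The closest result to Theorem \ref{t:global_intro} is \cite[Theorems 3.4 and 3.5]{AKT}.

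\subsection{Novelties}
\begin{itemize}
\item \emph{No attracting equilibrium is needed.} The proof in \cite{AKT} brings the solution close to a positive equilibrium. Boundary equilibria are therefore covered there only under an additional lower bound on the deterministic solution \cite[Remark 3.6]{AKT}. We contract the spatial fluctuations directly, whatever the averages do. This adapts to random transport the large diffusion argument of Conway, Hoff and Smoller \cite{CHS78} and the use of dissipation times by Iyer, Xu and Zlato\v{s} \cite{IXZ21}. It also removes the conditions $q>2$ and, for $d\geq5$, $q>(d-2)(h-1)$ from \cite{AKT}, and it gives a deterministic constant in the decay estimate.
\item \emph{A stable blow-up mechanism with detailed balance.} The network produces the geometry of its own singularity, through the extinction of one species in a fast annihilation. That such a reaction separates the positive and negative parts of a solution of the heat equation is classical \cite{E80}, and so is the use of self-similar subsolutions \cite{SW97}. Combining the two gives a proof by comparison, which survives perturbations of the data and of the Laplacian.
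\end{itemize}

\subsection{A concrete network with blow-up}
Let $n=h-1$ and $m=\lfloor (n-1)/4\rfloor$. The network in Theorem \ref{t:blowup_intro} has seven species and five reversible reactions:
\begin{equation}\label{eq:network}
\begin{aligned}
nA+P&\;\rightleftharpoons\;(n-2)A+B+P, &\qquad nX&\;\rightleftharpoons\;Y,\\
nB+Q&\;\rightleftharpoons\;2mA+X+Q, &\qquad (n-m)B+Q&\;\rightleftharpoons\;X+Q.\\
(n-1)A+P+Q&\;\rightleftharpoons\;Z,
\end{aligned}
\end{equation}
Each reaction has the same rate constant in both directions. These constants are $\kappa_1,\kappa_2,\kappa_3$ in the left column and $1$ in the right column. All diffusivities equal $1$, except for that of $B$, which is small.

The order $h$ that we need is large, and we have not tried to minimize it. Blow-up for networks of low order, cubic ones for instance, remains open. We also leave open what happens for spatially rough noise.

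\subsection{Notation}
We write $\ol v=\int_{\T^d}v\,\dd x$, $\Z^d_0=\Z^d\setminus\{0\}$ and $x_+=x\vee0$. For concentration vectors, $|c|=\sum_i|c_i|$ and $\|v\|_{L^p}=\sum_i\|v_i\|_{L^p(\T^d)}$. The norm of an operator from $L^p$ to $L^{p'}$ is denoted by $\|\cdot\|_{p\to p'}$, and $\Pi$ is the averaging operator $\Pi v=\ol v$.

\section{Preliminaries}\label{s:prelim}
\subsection{Reaction networks}
A network is a finite set of reactions $y\to y'$, with complexes $y,y'\in\N_0^\ell$ and rate constants $\kappa_{y\to y'}>0$. Its order is the largest value of $|y|$, and its nonlinearity is the polynomial
\[
f(c)=\sum_{y\to y'}\kappa_{y\to y'}\,c^y\,(y'-y),\qquad c^y=\prod_ic_i^{y_i}.
\]
On bounded subsets of $\R^\ell_{\geq0}$ one has $f_i(c)\geq-Cc_i$. The values of $f$ lie in the span $\cS$ of the vectors $y'-y$. A \emph{positive class} is a set $(c+\cS)\cap\R^\ell_{\geq0}$ with $c\in\R^\ell_{>0}$. The network has \emph{no boundary equilibria} if every zero of $f$ in a positive class belongs to $\R^\ell_{>0}$; this is the hypothesis of \cite{AKT}.

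The network \emph{dissipates mass} if $\mathsf m\cdot f\leq0$ on $\R^\ell_{\geq0}$ for some $\mathsf m\in\R^\ell_{>0}$, and \emph{conserves mass} if $\mathsf m\cdot f\equiv0$. It is \emph{complex balanced} if, at some $c^*\in\R^\ell_{>0}$, the fluxes $\kappa_{y\to y'}(c^*)^y$ into and out of each complex have the same sum. This holds in particular if it is \emph{detailed balanced}, which means that each reaction has the same flux at $c^*$ as its reverse. Complex balance implies \cite{HJ72}
\begin{equation}\label{eq:HJ}
\sum_if_i(c)\log(c_i/c_i^*)\leq0\quad\text{ for all }c\in\R^\ell_{>0}.
\end{equation}

\subsection{The noise and its flow}
We use the noise of \cite{AKT,FL21}. Let $d\geq2$, $c_d=\frac d{d-1}$ and $\sigma_{k,\alpha}(x)=a_{k,\alpha}e^{2\pi\mathrm ik\cdot x}$, where $(a_{k,\alpha})_{\alpha=1}^{d-1}$ is an orthonormal basis of $k^\perp$ and $a_{-k,\alpha}=a_{k,\alpha}$. The complex Brownian motions $W^{k,\alpha}$ have independent standard real and imaginary parts, and they are independent apart from the relation $W^{-k,\alpha}=\ol{W^{k,\alpha}}$. By a \emph{noise} we mean a pair $(\nu,\theta)$ in which $\nu\geq0$ and $\theta$ is real, finitely supported and radial, with $\|\theta\|_{\ell^2}=1$. The It\^o--Stratonovich correction in \eqref{eq:RDE} is then $\nu\Delta v_i$. If $\nu=0$, we also allow $d=1$.

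Consider the stochastic flow
\[
\dd\phi_t=-\sqrt{c_d\nu}\sum_{k,\alpha}\theta_k\sigma_{k,\alpha}(\phi_t)\circ\dd W_t^{k,\alpha},\qquad\phi_0=\mathrm{id}.
\]
Outside a null set, which we discard once and for all, $t\mapsto\phi_t$ is a continuous path of volume preserving $C^\infty$-diffeomorphisms \cite[Chapter 4]{K90}. Put
\[
g(t)=(D\phi_t)^{-1}(D\phi_t)^{-\top},\qquad\Delta_gu=\nabla\cdot(g(t)\nabla u).
\]
By the It\^o--Wentzell formula, an adapted and spatially smooth process $v$ solves \eqref{eq:RDE} if and only if $u(t)=v(t)\circ\phi_t$ solves the random PDE
\begin{equation}\label{eq:Lagr}
\partial_tu_i=\nu_i\Delta_gu_i+f_i(u).
\end{equation}
We need two further standard facts. For every noise and all $t,\delta>0$,
\begin{equation}\label{eq:support}
\P\Big(\sup_{s\leq t}\|g(s)-I\|_{C^5}\leq\delta\Big)>0,\qquad
\lim_{t\downarrow0}\P\Big(\sup_{s\leq t}\|g(s)-I\|_{C^5}\leq\delta\Big)=1.
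\end{equation}
The second follows from path continuity. The first is a case of the support theorem for flows, by which the constant path $\mathrm{id}$ lies in the support of the law of $\phi$ in $C([0,t];C^6)$ \cite[Section 5.7]{K90}. It also follows from the support theorem for the Brownian rough path \cite{LQZ02} and the continuity of flows with respect to the driving rough path \cite[Chapter 11]{FV10}.

Let $S_i(t,s)$ be the solution operator of the $i$-th equation in \eqref{eq:RDE} with $f=0$, and let $S=\mathrm{diag}(S_1,\dots,S_\ell)$. It is defined pathwise through \eqref{eq:Lagr}. It depends only on the Brownian increments in $[s,t]$, and its law depends only on $t-s$.

\begin{lemma}[Bounds that do not depend on the noise]\label{l:nash}
The operators $S_i(t,s)$ preserve positivity, are contractions on every $L^p$, and satisfy $S_i\Pi=\Pi S_i=\Pi$. For $\varrho(t)=S_i(t,s)\varrho_0$, we have $\frac{\dd}{\dd t}\|\varrho\|_{L^2}^2=-2\nu_i\|\nabla\varrho\|_{L^2}^2$. Moreover, with $C$ depending only on $d$ and $\nu_i$,
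\[
\|S_i(t,s)\|_{p\to p'}\leq C(t-s)^{-\frac d2(\frac1p-\frac1{p'})}\quad\text{ for }0<t-s\leq1,\ \ 1\leq p\leq p'\leq\infty.
\]
\end{lemma}

This is Nash's estimate \cite{N58}, whose uniformity in incompressible drifts is well known (see, e.g., \cite{CKRZ08}). The argument is recalled in Appendix \ref{app}.

\section{Statement of the main results}
\subsection{Solution concept and local well-posedness}
Throughout, the network has order at most $h$, where $h\geq2$, and
\begin{equation}\label{eq:q}
q\in(1,\infty),\qquad\gamma:=\frac{d(h-1)}{2q}<1.
\end{equation}

\begin{definition}
A \emph{classical solution} on $[0,\tau)$ is a map $v\in C([0,\tau);L^q)\cap C((0,\tau);C^\infty)$ such that $v(0)=v_0$ and $v(t)\circ\phi_t$ solves \eqref{eq:Lagr} on $(0,\tau)\times\T^d$.
\end{definition}

\begin{proposition}[Local well-posedness]\label{p:local}
For every $v_0\in L^q(\T^d;\R^\ell_{\geq0})$, there is a unique maximal classical solution $(v,\tau)$. It is adapted and non-negative, and $\lim_{t\uparrow\tau}\|v(t)\|_{L^q}=\infty$ if $\tau<\infty$. Smooth, strictly positive data give solutions that are spatially smooth and strictly positive on $[0,\tau)$. For every $N\geq1$, there are $t_N\in(0,1]$ and $C_N\geq N$, independent of the noise and of its realization, such that $\|v_0\|_{L^q}\leq N$ implies $\tau>t_N$ and
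\begin{equation}\label{eq:local}
\|v(t)\|_{L^q}+t^{d/(2q)}\|v(t)\|_{L^\infty}\leq C_N\quad\text{ for }0<t\leq t_N.
\end{equation}
\end{proposition}

The proof is in Appendix \ref{app}. In the range \eqref{eq:q}, the solutions considered in \cite{AKT} are classical by \cite[Proposition 3.2 and Lemma 3.3]{AKT}, and their $L^q$-norm is unbounded at a finite lifetime by \cite[Corollary 2.11]{AV23}. They therefore coincide with $(v,\tau)$.

\subsection{Statement of the main results}
\begin{theorem}[Global classical solutions by transport noise]\label{t:global}
Let $d\geq2$, let \eqref{eq:q} hold, and let $\cO$ be a bounded subset of $L^q(\T^d;\R^\ell_{\geq0})$. Assume one of the following conditions:
\begin{enumerate}[label={\rm(H\arabic*)}]
\item\label{H1} the network is complex balanced;
\item\label{H2} the network dissipates mass;
\item\label{H3} there are $\rho,M>0$ such that every solution of $\dot c=f(c)$ with $|c(0)-\ol{v_0}|\leq\rho$ for some $v_0\in\cO$ is global and satisfies $\sup_{t\geq0}|c(t)|\leq M$.
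\end{enumerate}
Then, for all $\varepsilon\in(0,1)$ and $\chi>0$, there is $\vartheta>0$ with the following property. For every noise with $\nu\geq\vartheta^{-1}$ and $\|\theta\|_{\ell^\infty}\leq\vartheta$, there is an event $\Omega_*$ with $\P(\Omega_*)>1-\varepsilon$ on which, simultaneously for all $v_0\in\cO$,
\begin{enumerate}[{\rm(1)}]
\item $\tau=\infty$;
\item $\|v(t)-\ol v(t)\|_{L^p}\leq4e^{-\chi t}\|v_0-\ol{v_0}\|_{L^p}$ for all $t\geq0$ and $p\in[1,q]$;
\item there is a bounded solution of $\dot c=f(c)$ with $c(0)\in\ol{v_0}+\cS$, $|c(0)-\ol{v_0}|\leq\varepsilon$ and
\[
\|v(t)-c(t)\|_{L^\infty}\leq\varepsilon e^{-\chi t}\quad\text{ for all }t\geq1.
\]
\end{enumerate}
\end{theorem}

The conditions on the noise are met by taking $\nu$ large and $\theta$ constant on $\{0<|k|\leq K\}$ with $K$ large. Case \ref{H1} contains \cite[Theorems 3.4 and 3.5]{AKT}. Some hypothesis on the ODE is unavoidable, because the noise does not act on spatially constant solutions.

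\begin{remark}[Weakly reversible networks]
The recent preprint \cite[Section 3]{OAI26} constructs, for every weakly reversible network, compact forward invariant subsets of $\R^\ell_{>0}$ that contain any prescribed compact subset of $\R^\ell_{>0}$. Granting this result, which we use nowhere else, \ref{H3} holds for all weakly reversible networks whenever the averages $\ol{v_0}$ lie in a compact subset of $\R^\ell_{>0}$.
\end{remark}

\begin{theorem}[Blow-up with and without noise]\label{t:blowup}
For every $d\geq1$, there is $h_0$ such that, for each integer $h\geq h_0$, the rate constants and the diffusivity of $B$ in \eqref{eq:network} can be chosen as follows. The network has order $h$, conserves mass, is detailed balanced, and has no boundary equilibria. There are $\lambda_0>0$ and non-empty sets $\cU_\lambda\subseteq C^\infty(\T^d;\R^7_{>0})$, $0<\lambda\leq\lambda_0$, which are open for the $C^4$-norm and satisfy
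\begin{equation}\label{eq:critical}
\sup_{\lambda\leq\lambda_0}\,\sup_{v_0\in\cU_\lambda}\|v_0\|_{L^{d(h-1)/2}}<\infty,\qquad\ol{v_0}\in[\tfrac12,3]^7\ \text{ for all }v_0\in\cU_\lambda,
\end{equation}
such that the following assertions hold.
\begin{enumerate}[{\rm(1)}]
\item If $\nu=0$, then $\tau\leq\lambda^2$ for all $v_0\in\cU_\lambda$.
\item If $d\geq2$, then for every noise there are events $E_\lambda$ on which $\tau\leq\lambda^2$ for all $v_0\in\cU_\lambda$, and
\[
\P(E_\lambda)>0\ \text{ for all }\lambda\leq\lambda_0,\qquad\lim_{\lambda\downarrow0}\P(E_\lambda)=1.
\]
\end{enumerate}
\end{theorem}

The sets $\cU_\lambda$ do not depend on the noise. By the second condition in \eqref{eq:critical}, the conserved quantities stay in a compact set of the kind required in \cite{AKT}. Note also that solutions depending only on $x_1$ give deterministic blow-up in all dimensions with the order $h_0$ obtained for $d=1$.

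\subsection{Proof strategy}
For Theorem \ref{t:global}, we show that $S(t_0,0)$ is close to $\Pi$ in operator norm for a short time step $t_0$. By subcriticality, the reaction has little effect during one step. The fluctuation $v-\ol v$ is then controlled by a product of independent random factors that do not depend on the data.

For Theorem \ref{t:blowup}, the difference $P-Q$ solves a heat equation. We arrange that the region where it is positive shrinks to a point $(T,x_*)$, so that it is approximately the paraboloid $|x-x_*|^2<2d(T-t)$. The third reaction in \eqref{eq:network} removes $Q$ inside this region and $P$ outside it. Inside, $P$ catalyzes the storage of the mobile species $A$ as the slow species $B$. Once the front has passed, $Q$ catalyzes the release of part of this store as $A$, some of which diffuses back inside. Both concentrations grow at every scale, and this speeds up the reactions enough to keep pace with the front. At high concentrations, the reverse reactions are negligible. The mass that is not recycled goes into the waste $X$. The reaction $nX\rightleftharpoons Y$ keeps $X$ under control, and the last reaction rules out boundary equilibria.

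\section{Contraction of fluctuations -- Proof of Theorem \ref{t:global}}
\subsection{Mixing in operator norm}
Step 1 below is a version of the estimates in \cite{FGL24,G20,L21}. Step 2 makes it uniform in the initial datum.

\begin{lemma}\label{l:mixing}
For all $t_0\in(0,1]$ and $\eta>0$, there is $\vartheta>0$ such that $\nu\geq\vartheta^{-1}$ and $\|\theta\|_{\ell^\infty}\leq\vartheta$ imply
\[
\E\max_{1\leq i\leq\ell}\|S_i(t_0,0)-\Pi\|_{1\to\infty}\leq\eta.
\]
\end{lemma}

\begin{proof}
It suffices to treat one index $i$. Put $t=t_0/4$.

\smallskip
\emph{Step 1: For every $\beta>0$, there is $\vartheta>0$ such that $\E\|S_i(t,0)\varrho_0\|_{L^2}^2\leq\beta\|\varrho_0\|_{L^2}^2$ for all deterministic $\varrho_0\in L^2$ with mean zero.}
Let $\|\varrho_0\|_{L^2}=1$ and $\varrho(s)=S_i(s,0)\varrho_0$. Set $e_j=e^{2\pi\mathrm ij\cdot x}$ and $\lambda_j=4\pi^2|j|^2(\nu+\nu_i)$ for $j\in\Z^d_0$. The It\^o form of the equation and an integration by parts give
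\[
(\varrho(s),e_j)=e^{-\lambda_js}(\varrho_0,e_j)-\sqrt{c_d\nu}\sum_{k,\alpha}\theta_k\int_0^se^{-\lambda_j(s-r)}\Big(\int_{\T^d}\varrho(r)\,\sigma_{k,\alpha}\cdot\nabla e_{-j}\,\dd x\Big)\dd W_r^{k,\alpha}.
\]
The fields $\sigma_{k,\alpha}$ are orthonormal and $\|\varrho(r)\|_{L^2}\leq1$. By the It\^o isometry and Bessel's inequality, the second moment of the last term is at most
\[
2c_d\nu\|\theta\|_{\ell^\infty}^2\frac{4\pi^2|j|^2}{2\lambda_j}\leq2\|\theta\|_{\ell^\infty}^2.
\]
By Lemma \ref{l:nash}, $\|\varrho(s)\|_{L^2}$ is non-increasing and $\int_0^t\|\nabla\varrho\|_{L^2}^2\,\dd s\leq\frac1{2\nu_i}$. Separating the modes $|j|\leq J$ from the others, we get
\[
\E\|\varrho(t)\|_{L^2}^2\leq\frac1t\int_0^t\E\|\varrho(s)\|_{L^2}^2\,\dd s\leq\frac1{8\pi^2\nu t}+2(2J+1)^d\|\theta\|_{\ell^\infty}^2+\frac1{8\pi^2\nu_iJ^2t}.
\]
It remains to choose $J$ large and then $\vartheta$ small.

\smallskip
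\emph{Step 2: Conclusion.}
The operator $K=S_i(2t,t)-\Pi$ has values of mean zero. Its Hilbert--Schmidt norm on $L^2$ is at most $\|S_i(2t,t)\|_{2\to\infty}\leq Ct^{-d/4}$. Since $S_i(3t,2t)$ is independent of $K$, we may apply Step 1 to the image under $K$ of each element of an orthonormal basis. This yields $\E\|S_i(3t,2t)K\|_{\rm HS}^2\leq C\beta t^{-d/2}$. Finally,
\[
S_i(4t,0)-\Pi=S_i(4t,3t)\,\big[S_i(3t,2t)K\big]\,S_i(t,0),
\]
so Lemma \ref{l:nash} gives $\E\|S_i(4t,0)-\Pi\|_{1\to\infty}\leq Ct^{-3d/4}\beta^{1/2}$. Now take $\beta$ small.
\end{proof}

\subsection{Proof of Theorem \ref{t:global}}
\begin{proof}[Proof of Theorem \ref{t:global}]
Let $N\geq1$ be a bound for $\cO$ in $L^q$.

\smallskip
\emph{Step 1: Under \ref{H1} or \ref{H2}, there is $M$, independent of the noise and of $v_0\in\cO$, such that $|\ol v(t)|\leq M$ for all $t<\tau$.}
Under \ref{H2}, $\mathsf m\cdot\ol v$ is non-increasing. Under \ref{H1}, \eqref{eq:Lagr} and \eqref{eq:HJ} show that the entropy
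\[
\sum_i\int_{\T^d}\Big(v_i\log\frac{v_i}{c_i^*}-v_i+c_i^*\Big)\dd x
\]
is non-increasing along smooth, strictly positive solutions. Adding a small constant to $v(t_N)$ and using continuous dependence, we obtain the same for $v$ on $[t_N,\tau)$. The entropy controls the $L^1$-norm, so the claim follows from \eqref{eq:local}. In these two cases we put $\rho=1$.

\smallskip
\emph{Step 2: Choice of the time step and of the event.}
For $t_0\in(0,t_N]$, let $R=20C_Nt_0^{-d/(2q)}$. Let $f_R(c)=\psi(c/R)f(c)$, where $\psi\in C_c^\infty(\R^\ell)$ equals $1$ on $\{|c|\leq1\}$. Define
\[
t^*=\sup\{t\in[t_0,\tau)\,:\,\|v(s)\|_{L^\infty}\leq R\text{ for all }s\in[t_0,t]\}.
\]
By \eqref{eq:local}, $t^*>t_0$. As $f$ has degree at most $h$, there is $C_1$, independent of $t_0$, such that $L(t)=C_1(t\wedge t_0)^{-\gamma}$ has the following two properties. The Lipschitz constant of $f_R$ is at most $L(t_0)$, and, with $w=v-\ol v$,
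\begin{equation}\label{eq:lip}
\|f(v(t))-f(\ol v(t))\|_{L^p}\leq L(t)\|w(t)\|_{L^p}\quad\text{ for }0<t<t^*,\ \ p\in[1,\infty].
\end{equation}
The integral of $L$ over any interval of length $t_0$ is at most $\epsilon_0=C_1t_0^{1-\gamma}/(1-\gamma)$. We fix $t_0$ so small that
\begin{equation}\label{eq:t0}
\begin{gathered}
\epsilon_0\leq\tfrac1{16},\qquad24N\epsilon_0\leq\rho\wedge\varepsilon,\qquad R\geq2M+2,\\
(2R+1)2^{-t/t_0}\leq\varepsilon e^{-\chi t}\ \text{ for all }t\geq1.
\end{gathered}
\end{equation}
In particular, $2^{-1/t_0}\leq e^{-\chi}$.

Let $t_j=jt_0$ for $j\geq1$. The random variables
\[
\xi_j=\max_i\|S_i((j+1)t_0,jt_0)-\Pi\|_{1\to\infty},\qquad j\geq0,
\]
are independent and identically distributed. Choose $\vartheta$ by Lemma \ref{l:mixing} with $\eta=\varepsilon/5$, and set
\[
\Omega_*=\Big\{\sup_{J\geq1}\frac1J\sum_{j=0}^{J-1}\xi_j\leq\frac14\Big\}.
\]
The maximal ergodic inequality gives $\P(\Omega\setminus\Omega_*)\leq4\E\xi_0<\varepsilon$. On $\Omega_*$, the inequality of arithmetic and geometric means gives
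\begin{equation}\label{eq:product}
\prod_{j=0}^{J-1}(\xi_j+\tfrac14)\leq2^{-J}\quad\text{ for all }J\geq1.
\end{equation}
The rest of the proof is pathwise on $\Omega_*$.

\smallskip
\emph{Step 3: For $t<t^*$ and $p\in[1,q]$, we have}
\begin{equation}\label{eq:decay}
\|w(t)\|_{L^p}\leq4\cdot2^{-t/t_0}\|w(0)\|_{L^p},\qquad\|w(t)\|_{L^\infty}\leq\tfrac45R\,2^{-\lfloor t/t_0\rfloor}\ \text{ \emph{if} }t\geq t_0.
\end{equation}
Duhamel's formula reads
\[
w(t)=\big(S(t,s)-\Pi\big)w(s)+\int_s^tS(t,r)(I-\Pi)\big[f(v(r))-f(\ol v(r))\big]\dd r,
\]
and the first term also equals $S(t,s)w(s)$. Take $s=jt_0$. By \eqref{eq:lip} and Gr\"onwall's lemma, $\|w(t)\|_{L^p}\leq e^{2\epsilon_0}\|w(s)\|_{L^p}\leq2\|w(s)\|_{L^p}$ for $s\leq t\leq s+t_0$. Inserting this in the formula, we find
\[
\|w(t_{j+1})\|_{L^p}\leq(\xi_j+4\epsilon_0)\|w(jt_0)\|_{L^p}\leq(\xi_j+\tfrac14)\|w(jt_0)\|_{L^p}.
\]
These bounds hold up to time $t^*$, for $p\leq q$ if $j=0$ and for all $p\in[1,\infty]$ if $j\geq1$. Together with \eqref{eq:product}, they give the first claim. For the second, use $\|w(t_0)\|_{L^\infty}\leq R/10$ and $\prod_{j=1}^{J-1}(\xi_j+\frac14)\leq4\cdot2^{-J}$.

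\smallskip
\emph{Step 4: The average is bounded by $M$, and $t^*=\tau=\infty$.}
On $(0,t^*)$, we have $\frac{\dd}{\dd t}\ol v=f_R(\ol v)+e(t)$ with $e=\ol{f(v)}-f(\ol v)$. By \eqref{eq:lip} and \eqref{eq:decay}, $|e(t)|\leq8NL(t)2^{-t/t_0}$. Summing over intervals of length $t_0$, we get
\begin{equation}\label{eq:error}
\int_t^{t^*}e^{L(t_0)(r-t)}|e(r)|\,\dd r\leq8N\epsilon_02^{-t/t_0}\sum_{j\geq0}e^{(j+1)/16}2^{-j}\leq24N\epsilon_02^{-t/t_0}.
\end{equation}
Let $(\Psi_t)_{t\in\R}$ be the flow of $f_R$. Then
\begin{equation}\label{eq:pullback}
\Big|\frac{\dd}{\dd r}\Psi_{t-r}(\ol v(r))\Big|=\big|D\Psi_{t-r}(\ol v(r))e(r)\big|\leq e^{L(t_0)|r-t|}|e(r)|.
\end{equation}
Hence $b(r)=\Psi_{-r}(\ol v(r))$ satisfies $|b(r)-\ol{v_0}|\leq\rho\wedge\varepsilon$ for all $r<t^*$. Under \ref{H3}, the solution of $\dot c=f(c)$ starting at $b(r)$ is bounded by $M\leq R$. It thus coincides with the $f_R$-trajectory, and $|\ol v(r)|=|\Psi_r(b(r))|\leq M$. Under \ref{H1} or \ref{H2}, this bound is Step 1.

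In all cases, \eqref{eq:decay} gives $\|v(t)\|_{L^\infty}\leq M+\frac25R\leq\frac9{10}R$ on $[t_0,t^*)$. By continuity, $t^*=\tau$, and by Proposition \ref{p:local}, $\tau=\infty$. This proves (1) and (2).

\smallskip
\emph{Step 5: Proof of {\rm(3)}.}
By \eqref{eq:error} and \eqref{eq:pullback}, $b(r)$ has a limit $b_\infty$ as $r\to\infty$, and $|b_\infty-\ol{v_0}|\leq\varepsilon$. The limit lies in $\ol{v_0}+\cS$, since $f$ and $f_R$ take values in $\cS$. The same estimates show that $c(t)=\Psi_t(b_\infty)$ satisfies $|c(t)-\ol v(t)|\leq2^{-t/t_0}$. Therefore $|c|\leq M+1\leq R$, so $\dot c=f(c)$. For $t\geq1$, \eqref{eq:decay} gives $\|v(t)-c(t)\|_{L^\infty}\leq(2R+1)2^{-t/t_0}$, and \eqref{eq:t0} concludes the proof.
\end{proof}

\section{The network and its self-similar barriers}\label{s:barriers}
From now on, $n=h-1\geq5\vee(d+2)$, $m=\lfloor(n-1)/4\rfloor$ and $a=\frac2{n-1}$. Concentrations are denoted by the same letters as the species.

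\subsection{Structure of the network}
The net rates of the reactions in \eqref{eq:network} are
\begin{gather*}
R_1=\kappa_1PA^{n-2}(A^2-B),\qquad R_2=\kappa_2Q(B^n-A^{2m}X),\qquad R_3=\kappa_3(A^{n-1}PQ-Z),\\
R_4=X^n-Y,\qquad R_5=Q(B^{n-m}-X).
\end{gather*}
With $\mathcal H=\partial_t-\Delta_g$, the system \eqref{eq:Lagr} becomes
\begin{equation}\label{eq:system}
\left\{
\begin{aligned}
\mathcal HA&=-2R_1+2mR_2-(n-1)R_3,\\
(\partial_t-\nu_B\Delta_g)B&=R_1-nR_2-(n-m)R_5,\\
\mathcal HP=\mathcal HQ&=-R_3,\qquad\mathcal HZ=R_3,\\
\mathcal HX&=R_2+R_5-nR_4,\qquad\mathcal HY=R_4.
\end{aligned}\right.
\end{equation}

\begin{lemma}\label{l:network}
For all $\kappa_1,\kappa_2,\kappa_3>0$, the network \eqref{eq:network} has order $n+1$, conserves mass, is detailed balanced, and has no boundary equilibria.
\end{lemma}

\begin{proof}
The order is read off from \eqref{eq:network}, and detailed balance holds at $(1,\dots,1)$. Every reaction preserves the three quantities
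\[
P+Z,\qquad Q+Z,\qquad A+2B+2(n-m)(X+nY)+(n-1)Z.
\]
Their sum is a mass with positive weights, and all three are positive on a positive class.

Consider an equilibrium in such a class. The equations for $Z$ and $Y$ give $R_3=R_4=0$, that is, $Z=A^{n-1}PQ$ and $Y=X^n$. If $P=0$ or $Q=0$, then $Z=0$, which is impossible. So $P,Q>0$. If $A=0$, the equation for $A$ forces $B=0$, and then the equation for $X$ forces $X=0$. The third quantity would vanish, so $A>0$ and $Z>0$. If $B=0$, the reaction term for $B$ is at least $R_1>0$; hence $B>0$. If $X=0$, the reaction term for $X$ is $R_2+R_5>0$; hence $X,Y>0$.
\end{proof}

\subsection{The profiles}
For $z\geq0$, set
\[
\pi_+(z)=(1-z)_+,\qquad\pi_-(z)=(z-1)_+,\qquad\cL U=\tfrac2dzU''+(1-z)U'.
\]
The variable $z$ will be $|x-x_*|^2/(2d(T-t))$, and $\pi_+$ and $\pi_-$ will be the approximate profiles of $P$ and $Q$. The next lemma provides lower barriers for $A$ and $B$.

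\begin{lemma}[Subsolution profiles]\label{l:profiles}
If $n$ is sufficiently large in terms of $d$, there are $\kappa_1,\kappa_2>0$, $z_0>3$, $U\in C^2([0,z_0])$ and $V\in C^2([0,3])$ such that
\begin{gather*}
0<U\leq2\text{ on }[0,z_0),\qquad U(z_0)=0,\qquad U\geq\tfrac12\text{ on }[0,3],\\
0<V\leq1\text{ on }[0,3),\qquad V(3)=0,
\end{gather*}
and, with $V$ extended by zero,
\begin{align}
aU-\cL U+2\kappa_1\pi_+U^n&<2m\kappa_2\pi_-V^n&&\text{on }[0,z_0],\label{eq:U}\\
aV+zV'+n\kappa_2\pi_-V^n&<\kappa_1\pi_+U^n&&\text{on }[0,3].\label{eq:V}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: Choices that do not depend on $n$.}
With $\omega(z)=z^{d/2-1}e^{-dz/2}$, we have $\cL w=\frac2{d\omega}(z\omega w')'$. For a continuous function $\Sigma\geq0$ supported in $[1,2]$, define $w$ by
\[
w(0)=0,\qquad w'(z)=\frac d{2z\omega(z)}\int_0^z(4-\Sigma(r))\,\omega(r)\,\dd r.
\]
Then $w\in C^2([0,\infty))$ and $\cL w=4-\Sigma$. On $[0,1]$, the function $w$ is increasing and does not depend on $\Sigma$. We may therefore set $b=\frac1{10}e^{-2w(1)}$ before choosing $\Sigma$. For $\Gamma>0$, let
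\[
G(z)=1+16z^3+\tfrac\Gamma2(z-1)_+^2,\qquad\Sigma(z)=\frac{b\Gamma}{4G(z)}(z-1)_+(2-z)_+.
\]
As $\Gamma\to\infty$, $\Sigma$ increases on $(1,2)$ to $\frac{b(2-z)}{2(z-1)}$, which is not integrable. Fix $\Gamma$ such that $\int_0^\infty\Sigma\,\omega\,\dd z>4\int_0^\infty\omega\,\dd z$. Then $w'(z)\leq-cz^{-d/2}e^{dz/2}$ for $z\geq2$, with some $c>0$. Thus $w$ is bounded above and tends to $-\infty$.

\smallskip
\emph{Step 2: Definition of the profiles.}
With $\varrho(z)=1-(z-2)_+^2$, let
\[
U=1+\frac w{n-1},\qquad V=b\,\varrho\,G^{-1/(n-1)},\qquad\kappa_1=\frac{5b}{n-1},\qquad\kappa_2=\frac{\Gamma b^{1-n}}{n(n-1)},
\]
and let $z_0$ be the first zero of $U$. For large $n$, we have $U<\frac32$ everywhere and $U\geq\frac12$ on $[0,3]$, so $z_0>3$. On $[0,1]$, we have $1\leq U^n\leq e^{2w(1)}$.

\smallskip
\emph{Step 3: Proof of \eqref{eq:V}.}
A direct computation gives $2G-zG'+\Gamma\pi_-=2-16z^3$. Since $\varrho^n\leq\varrho$ on $[0,3]$, it follows that
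\[
aV+zV'+n\kappa_2\pi_-V^n\leq\frac{b\,\varrho\,G^{-n/(n-1)}}{n-1}(2-16z^3)+bz\varrho'G^{-1/(n-1)}.
\]
For $\frac12<z\leq3$, the right-hand side is negative; at $z=3$ this is due to $\varrho'(3)<0$. For $z\leq\frac12$, it is at most $\frac{2b}{n-1}<\frac{\kappa_1}2\leq\kappa_1\pi_+U^n$.

\smallskip
\emph{Step 4: Proof of \eqref{eq:U}.}
Multiplied by $n-1$, the left-hand side of \eqref{eq:U} equals
\[
2U-4+\Sigma+10b\pi_+U^n\leq2U-3+\Sigma<\Sigma.
\]
Multiplied by $n-1$, the right-hand side is non-negative, and on $[1,2]$ it equals
\[
\frac{2m}nG^{-1/(n-1)}\cdot\frac{b\Gamma(z-1)}G.
\]
The first factor tends to $\frac12$ uniformly on $[1,2]$ as $n\to\infty$. So this expression is at least $\Sigma$ for large $n$, which proves \eqref{eq:U}.

\smallskip
So far, $V$ is only of class $C^1$. Since $V'(3)<0$ and the two inequalities are strict on compact intervals, we may replace $V$ by a smooth function that vanishes at $3$ and is sufficiently close to it in $C^1([0,3])$.
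\end{proof}

\subsection{Choice of the remaining constants}\label{ss:constants}
Fix $n$ and the objects of Lemma \ref{l:profiles}. By compactness, there is $\eta\in(0,\frac14)$ such that
\begin{align}
aU-\cL U+2\kappa_1(\pi_++\eta)U^n+\eta&\leq2m\kappa_2(\pi_--\eta)V^n&&\text{on }[0,z_0],\label{eq:Ueta}\\
aV+zV'+n\kappa_2(\pi_-+2\eta)V^n+\eta&\leq\kappa_1(1-\eta)(\pi_+-\eta)_+(U-\eta)^n&&\text{on }[0,3].\label{eq:Veta}
\end{align}
Choose the diffusivity $\nu_B>0$ so small that
\begin{equation}\label{eq:nuB}
\nu_B\big|\tfrac2dzV''+V'\big|\leq\tfrac\eta2\quad\text{ on }[0,3].
\end{equation}

We also need an upper barrier for $P$. Put $c_0=\eta/z_0$, and choose $F\in C^2([0,\infty))$ with
\[
\pi_+<F\leq\pi_++\eta\ \text{ on }[0,z_0],\qquad F(z)=c_0(z-2)\ \text{ for }z\geq3.
\]
Then $c_1=\inf_{z\geq0}(F-\pi_+)>0$. Moreover, $F+\cL F=-c_0$ on $[3,\infty)$. Finally, choose $\kappa_3$ so large that
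\begin{equation}\label{eq:kappa3}
\tfrac12\,4^{1-n}c_1^2\,\kappa_3\geq1+\max_{[0,3]}|F+\cL F|.
\end{equation}
The system \eqref{eq:system} is now completely specified.

\section{Stable blow-up -- Proof of Theorem \ref{t:blowup}}
In this section, $\delta>0$ is a small parameter and $\lambda$ is the length scale of the data. Constants denoted by $C$, and those in $O(\cdot)$, depend only on the objects fixed in Section \ref{s:barriers} and on the cutoff $\psi$ below. They do not depend on $\delta$, $\lambda$, the data or the noise. We take $\delta$ small enough for the finitely many requirements that appear in the proof.

\subsection{The initial data}
Set
\[
H=\lambda^{-2/n},\qquad\mu=H\lambda^{-2}.
\]
Given $\delta$, choose $\lambda_0\leq\frac18$ such that
\begin{equation}\label{eq:lambda}
H\geq\delta^{-2}\quad\text{ and }\quad H\lambda^d\leq\delta^2\quad\text{ for all }\lambda\leq\lambda_0.
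\end{equation}
Let $\psi\in C_c^\infty(\{|\xi|<2\};[0,1])$ be equal to $1$ for $|\xi|\leq1$, and let
\[
\varphi_\delta(\xi)=\psi(\xi)\Big(\delta-\frac{|\xi|^2}{2d}\Big).
\]
Identifying $\T^d$ with $[-\frac12,\frac12)^d$, we define $\cU_\lambda$ as the set of smooth $v_0=(A_0,B_0,P_0,Q_0,X_0,Y_0,Z_0)$ such that
\begin{enumerate}[label={\rm(D\arabic*)}]
\item\label{D1} $\|P_0-Q_0-H\varphi_\delta(\cdot/\lambda)\|_{C^4}<1$;
\item\label{D2} $P_0\wedge Q_0<2$ and $Z_0<2$ on $\T^d$;
\item\label{D3} $A_0,B_0>H/\delta$ for $|x|\leq\lambda$;
\item\label{D4} $\frac12<v_{0,i}<2+\frac{2H}\delta\psi(\cdot/\lambda)$ on $\T^d$ for all $i$.
\end{enumerate}
These conditions are open in $C^4$. With $\Phi_0=H\varphi_\delta(\cdot/\lambda)$, they are satisfied by
\[
A_0=B_0=1+\tfrac H\delta\psi(\cdot/\lambda),\qquad P_0,Q_0=\tfrac12\Big(1+\sqrt{1+\Phi_0^2}\pm\Phi_0\Big),\qquad X_0=Y_0=Z_0=1.
\]
Since $H\lambda^{2/n}=1$, condition \ref{D4} bounds the $L^{dn/2}$-norm uniformly in $\lambda$. By \eqref{eq:lambda}, it also gives $\frac12\leq\ol{v_{0,i}}\leq2+C\delta\leq3$. This proves \eqref{eq:critical}.

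\subsection{The comparison argument}
\begin{proposition}[Pathwise blow-up]\label{p:blowup}
If $\delta$ is sufficiently small, $\lambda\leq\lambda_0$ and $v_0\in\cU_\lambda$, then $\tau\leq\lambda^2$ on the event
\[
E_\lambda=\Big\{\sup_{t\leq\lambda^2}\|g(t)-I\|_{C^5}\leq\delta\Big\}.
\]
\end{proposition}

\begin{proof}
Fix a realization in $E_\lambda$ and suppose that $\tau>\lambda^2$. Then \eqref{eq:system} has a bounded, strictly positive solution on $[0,\lambda^2]\times\T^d$, which is smooth in space and $C^1$ in time. Let $\Phi=P-Q$, so that $\mathcal H\Phi=0$.

\smallskip
\emph{Step 1: There are $T\in[\frac12\delta\lambda^2,2\delta\lambda^2]$ and $|x_*|\leq\lambda/2$ such that, with}
\[
s=T-t,\qquad z=\frac{|x-x_*|^2}{2ds},\qquad\mathcal C=\{0\leq t<T,\ |x-x_*|\leq\lambda/2\},
\]
\emph{we have}
\begin{equation}\label{eq:tip}
|\Phi-\mu s(1-z)|\leq C\delta\mu s(1+z)\quad\text{ on }\mathcal C.
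\end{equation}
The function $\varphi(t,\xi)=H^{-1}\Phi(\lambda^2t,\lambda\xi)$ solves $\partial_t\varphi=\nabla\cdot(g_\lambda\nabla\varphi)$ on the torus of side $1/\lambda$, where $\|g_\lambda(t)-I\|_{C^5}\leq\delta$ for $t\leq1$. By \ref{D1} and \eqref{eq:lambda}, $\|\varphi(0)-\varphi_\delta\|_{C^4}\leq\delta^2$.

Differentiate the equation up to four times, and absorb the fifth derivatives of $\varphi$ by ellipticity. This shows that $K=\sum_{|\beta|\leq4}|\partial^\beta\varphi|^2$ satisfies $\partial_tK\leq\nabla\cdot(g_\lambda\nabla K)+CK$. By the maximum principle, $\|\varphi(t)\|_{C^4}\leq C$, and hence $\|\partial_t\varphi(t)\|_{C^2}\leq C$, for $t\leq1$. Thus $\|\varphi(t)-\varphi_\delta\|_{C^2}\leq C\delta$ for $t\leq2\delta$. For such $t$ and for $|\xi|\leq1$, we deduce in turn that
\[
D^2\varphi=-\tfrac1dI+O(\delta),\qquad\partial_t\varphi=-1+O(\delta),\qquad\varphi=\delta-t-\frac{|\xi|^2}{2d}+O(\delta^2).
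\]
Consequently, $\max_{|\xi|\leq1}\varphi(t,\xi)$ vanishes at some time $t_*\in[\frac\delta2,2\delta]$, and it is then attained at a point $\xi_*=O(\delta)$. Both $\varphi$ and $\nabla\varphi$ vanish at $(t_*,\xi_*)$. Taylor's formula in space at time $t_*$, followed by an integration in time, gives
\[
\Big|\varphi(t,\xi)-(t_*-t)+\frac{|\xi-\xi_*|^2}{2d}\Big|\leq C\delta\big(t_*-t+|\xi-\xi_*|^2\big)
\]
for $t\leq t_*$ and $|\xi|\leq1$. This is \eqref{eq:tip} with $T=\lambda^2t_*$ and $x_*=\lambda\xi_*$.

\smallskip
For small $\delta$, the paraboloid $\{0\leq t<T,\ z\leq z_0\}$ lies in $\mathcal C$ and does not meet its lateral boundary. The amplitude of the barriers will be
\[
\Lambda(t)=(\mu s^2)^{-1/(n-1)}.
\]
Since $\Lambda(0)=Ht_*^{-a}$ and $a\leq\frac12$, we have
\begin{equation}\label{eq:Lambda}
\mu s\Lambda^n=\frac\Lambda s,\qquad\Lambda\geq H\geq\delta^{-2},\qquad\mu s\leq2\delta\Lambda,\qquad2\Lambda(0)<\frac H\delta.
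\end{equation}

\smallskip
\emph{Step 2: Let $\zeta\geq0$ solve $\mathcal H\zeta=X$ with $\zeta(0)=0$. Then}
\begin{equation}\label{eq:apriori}
P+Z\leq2\delta H\quad\text{ \emph{and} }\quad\sqrt\mu\,\zeta\leq C\delta H\quad\text{ \emph{on} }[0,T]\times\T^d.
\end{equation}
We have $\mathcal H(P+Z)=0$. By \ref{D1} and \ref{D2}, $P_0+Z_0\leq\Phi(0)_++4\leq\delta H+5\leq2\delta H$. The first bound thus follows from the maximum principle.

By conservation of mass, $\ol Y\leq C$. Integrating the equation for $Y$, we get
\[
\int_0^T\|X\|_{L^n}^n\,\dd t=\ol Y(T)-\ol Y(0)+\int_0^T\ol Y\,\dd t\leq C.
\]
Lemma \ref{l:nash}, H\"older's inequality and $n\geq d+2$ now yield
\[
\|\zeta(t)\|_{L^\infty}\leq C\int_0^t(t-r)^{-\frac d{2n}}\|X(r)\|_{L^n}\,\dd r\leq Ct^{1-\frac{d+2}{2n}}\leq C\lambda.
\]
Hence $\sqrt\mu\,\zeta\leq CH^{1/2}\leq C\delta H$.

\smallskip
\emph{Step 3: The three barriers and their boundary values.}
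Let
\[
\wt A=A+C_*\sqrt\mu\,\zeta,\qquad C_*=2^{2m+1}m\kappa_2z_0.
\]
By \eqref{eq:Lambda} and \eqref{eq:apriori}, $0\leq\wt A-A\leq C\delta\Lambda$. We claim that, on $\mathcal C$,
\begin{equation}\label{eq:claim}
{\rm(I)}\ \ \wt A>\Lambda U(z)\text{ if }z\leq z_0,\qquad{\rm(II)}\ \ B>\Lambda V(z)\text{ if }z\leq3,\qquad{\rm(III)}\ \ P<\mu sF(z).
\end{equation}
At $t=0$, (I) and (II) follow from \ref{D3} and \eqref{eq:Lambda}. By \eqref{eq:tip}, $\Phi_+\leq\mu s(\pi_++C\delta)$ on $\mathcal C$. As $\mu T\geq\frac12\delta H\geq\frac1{2\delta}$, condition \ref{D2} gives
\[
P_0\leq\Phi(0)_++2\leq\mu T(\pi_++C\delta)<\mu T(\pi_++c_1)\leq\mu TF,
\]
which is (III) at $t=0$.

By positivity, (I) holds where $z=z_0$ and (II) holds where $z=3$. Where $|x-x_*|=\lambda/2$, we have $z\geq3$, and therefore
\[
\mu sF(z)=c_0\mu\Big(\frac{\lambda^2}{8d}-2s\Big)\geq c_0H\Big(\frac1{8d}-4\delta\Big)>2\delta H\geq P.
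\]
So each inequality in \eqref{eq:claim} holds on the parabolic boundary of its domain.

We also record the equations satisfied by the barriers. One has $\partial_t\Lambda=a\Lambda/s$, $\partial_tz=z/s$, $|\nabla z|^2=2z/(ds)$ and $\Delta z=1/s$. Replacing $\Delta$ by $\Delta_g$ changes the action on a function $u$ by at most $C\delta(|D^2u|+|\nabla u|)$. Using \eqref{eq:nuB}, and the fact that $F'$ and $zF''$ are bounded, we obtain
\begin{align}
\mathcal H(\Lambda U)&\leq\frac\Lambda s(aU-\cL U+C\delta)&&\text{for }z<z_0,\label{eq:barU}\\
(\partial_t-\nu_B\Delta_g)(\Lambda V)&\leq\frac\Lambda s\Big(aV+zV'+\frac\eta2+C\delta\Big)&&\text{for }z<3,\label{eq:barV}\\
\mathcal H(\mu sF)&\geq-\mu(F+\cL F+C\delta)&&\text{on }\mathcal C.\label{eq:barF}
\end{align}

\smallskip
\emph{Step 4: Proof of \eqref{eq:claim}.}
Suppose that \eqref{eq:claim} fails. By Step 3, there is a first time $t_1\in(0,T)$ at which one of the inequalities becomes an equality, and this happens at an interior point of its domain. At time $t_1$, all three hold in the non-strict sense. Since $P,Q>0$ and $P-Q=\Phi$, \eqref{eq:tip} shows that, at time $t_1$ and for $z\leq z_0$,
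\begin{equation}\label{eq:bounds}
\begin{gathered}
\pi_+-\eta\leq\frac P{\mu s}\leq\pi_++\eta,\qquad\pi_--\eta\leq\frac Q{\mu s}\leq\pi_-+2\eta,\\
A\geq\Lambda(U-\eta),\qquad B\geq\Lambda V.
\end{gathered}
\end{equation}
In particular, $A\geq\Lambda/4$ for $z\leq3$. All the following estimates are made at the point of equality.

\smallskip
\emph{Equality in {\rm(I)}.} Here $\mathcal H(\wt A-\Lambda U)\leq0$ and $A\leq\Lambda U\leq2\Lambda$. By \eqref{eq:Lambda} and \eqref{eq:bounds},
\[
R_1\leq\kappa_1PA^n\leq\frac\Lambda s\kappa_1(\pi_++\eta)U^n,\qquad R_3\leq\kappa_3A^{n-1}PQ\leq C\mu\leq C\delta\frac\Lambda s.
\]
As $2m\leq\frac{n-1}2$ and $\Lambda\geq1$, we have $\mu s\Lambda^{2m}\leq\sqrt\mu$. Since $Q\leq\mu sz_0$, it follows that $2m\kappa_2QA^{2m}\leq C_*\sqrt\mu$. Therefore
\[
2mR_2+C_*\sqrt\mu\,X\geq2m\kappa_2QB^n\geq\frac\Lambda s\,2m\kappa_2(\pi_--\eta)V^n.
\]
Combining these estimates with \eqref{eq:system}, \eqref{eq:barU} and \eqref{eq:Ueta}, we get
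\[
\mathcal H(\wt A-\Lambda U)\geq\frac\Lambda s(\eta-C\delta)>0,
\]
a contradiction.

\smallskip
\emph{Equality in {\rm(II)}.} Here $(\partial_t-\nu_B\Delta_g)(B-\Lambda V)\leq0$ and $B=\Lambda V\leq\Lambda$. Thus $B/A^2\leq16/\Lambda\leq\eta$, and
\begin{align*}
R_1&\geq\kappa_1(1-\eta)PA^n\geq\frac\Lambda s\kappa_1(1-\eta)(\pi_+-\eta)_+(U-\eta)^n,\\
R_2&\leq\kappa_2QB^n\leq\frac\Lambda s\kappa_2(\pi_-+2\eta)V^n,\\
R_5&\leq QB^{n-m}\leq C\Lambda^{-m}\frac\Lambda s\leq C\delta\frac\Lambda s.
\end{align*}
By \eqref{eq:system}, \eqref{eq:barV} and \eqref{eq:Veta},
\[
(\partial_t-\nu_B\Delta_g)(B-\Lambda V)\geq\frac\Lambda s\Big(\frac\eta2-C\delta\Big)>0,
\]
again a contradiction.

\smallskip
\emph{Equality in {\rm(III)}.} By \eqref{eq:apriori}, $\kappa_3Z\leq C\delta\mu$. Hence \eqref{eq:system} and \eqref{eq:barF} give
\begin{equation}\label{eq:touchP}
0\leq\mathcal H(P-\mu sF)\leq\mu(F+\cL F+C\delta)-\kappa_3A^{n-1}PQ.
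\end{equation}
If $z\geq3$, the right-hand side is at most $\mu(-c_0+C\delta)<0$. If $z<3$, then $P=\mu sF\geq c_1\mu s$, and \eqref{eq:tip} gives
\[
Q=P-\Phi\geq\mu s\big(F-(1-z)-C\delta\big)\geq\tfrac12c_1\mu s.
\]
Since $A\geq\Lambda/4$, we obtain $A^{n-1}PQ\geq\frac12\,4^{1-n}c_1^2\mu$. By \eqref{eq:kappa3}, the right-hand side of \eqref{eq:touchP} is at most $\mu(-1+C\delta)<0$. This excludes the last case and proves \eqref{eq:claim}.

\smallskip
\emph{Step 5: Conclusion.}
By (II), $B(t,x_*)>V(0)\Lambda(t)\to\infty$ as $t\uparrow T$. Since $T\leq\lambda^2$, this contradicts the boundedness of the solution on $[0,\lambda^2]\times\T^d$.
\end{proof}

\subsection{Proof of Theorem \ref{t:blowup}}
\begin{proof}[Proof of Theorem \ref{t:blowup}]
Choose $h_0$ so that Lemma \ref{l:profiles} applies to all $n\geq h_0-1$, and fix the constants as in Subsection \ref{ss:constants}. The properties of the network are Lemma \ref{l:network}, and \eqref{eq:critical} was checked above. Fix $\delta$ as in Proposition \ref{p:blowup}. Neither $\delta$ nor $\lambda_0$ depends on the noise. If $\nu=0$, then $g\equiv I$, and Proposition \ref{p:blowup} gives (1). Assertion (2) follows from Proposition \ref{p:blowup} and \eqref{eq:support}.
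\end{proof}

\appendix
\section{Proofs of Lemma \ref{l:nash} and Proposition \ref{p:local}}\label{app}
Both arguments are standard. We include them to show that the constants do not depend on the noise. Composition with $\phi_t$ preserves all $L^p$-norms, so we may pass freely between \eqref{eq:RDE} and \eqref{eq:Lagr}. On bounded time intervals, the coefficients of $\Delta_g$ are elliptic, continuous in time and smooth in space.

\begin{proof}[Proof of Lemma \ref{l:nash}]
The equation $\partial_tu=\nu_i\Delta_gu$ obeys the maximum principle and preserves constants and integrals. This gives the first assertions. As $\phi_t$ preserves volume,
\[
\int_{\T^d}g(t)\nabla u\cdot\nabla u\,\dd x=\|\nabla(u\circ\phi_t^{-1})\|_{L^2}^2.
\]
This implies the energy identity. It also shows that Nash's inequality
\[
\|u\|_{L^2}^{2+4/d}\leq C\Big(\int_{\T^d}g(t)\nabla u\cdot\nabla u\,\dd x+\|u\|_{L^2}^2\Big)\|u\|_{L^1}^{4/d}
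\]
holds at every time with the constant of the flat torus. Inserting it in the energy identity and using the $L^1$-contraction, we get $\|S_i(t,s)\|_{1\to2}\leq C(t-s)^{-d/4}$ for $t-s\leq1$. The adjoint operator solves the same equation with $g$ reversed in time, so the same bound holds from $L^2$ to $L^\infty$. Composition and interpolation give the remaining cases.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:local}]
We solve
\[
v(t)=S(t,0)v_0+\int_0^tS(t,r)f(v(r))\,\dd r
\]
in the norm $\|v\|_*=\sup_{0<t\leq t'}\big(\|v(t)\|_{L^q}+t^{d/(2q)}\|v(t)\|_{L^\infty}\big)$, where $t'\leq1$. By Lemma \ref{l:nash}, the first term has norm at most $C_0N$. If $\|v\|_*,\|v'\|_*\leq2C_0N$, then
\[
\|f(v(r))-f(v'(r))\|_{L^p}\leq Cr^{-\gamma}\|v(r)-v'(r)\|_{L^p}\quad\text{ for }p\in\{q,\infty\}.
\]
To estimate the integral in $L^\infty$, use the $L^q\to L^\infty$ bound for $r<t/2$ and the $L^\infty$-contraction for $r>t/2$. The integral term then has Lipschitz constant at most $C(t')^{1-\gamma}$ for $\|\cdot\|_*$, and its norm at $v=0$ is at most $Ct'$. For small $t'$, depending only on $N$, $d$, $q$, $f$ and $(\nu_i)_i$, the contraction principle gives a solution, the bound \eqref{eq:local}, and Lipschitz dependence on $v_0\in L^q$.

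The solution is adapted, as a limit of Picard iterates. It is continuous in $L^q$ at $t=0$, and it is spatially smooth for $t>0$ by parabolic regularity for \eqref{eq:Lagr}. For smooth data, it is smooth up to $t=0$. Since $f_i(c)\geq-Cc_i$ on bounded subsets of $\R^\ell_{\geq0}$, the maximum principle shows that smooth, strictly positive data give strictly positive solutions. Non-negativity in general follows by approximation.

Any classical solution is bounded on compact subintervals of $(0,\tau)$. It therefore agrees with the fixed point started from its value at any time $s>0$, and so it satisfies \eqref{eq:local} with $t-s$ in place of $t$. Letting $s\downarrow0$, we find that it belongs to the ball used above, which proves uniqueness. The same construction applies at every starting time, with an existence time that depends only on the $L^q$-norm. This gives the maximal solution and the blow-up criterion.
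\end{proof}

\end{document}
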